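\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\title{Log terminal divisors for polarizations of exponential degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The log terminality theorem for pluri-theta divisors is shown to hold on a
general polarized abelian variety of large dimension $g$ and of any degree up
to $1.39^{g}$. It always fails for a certain type of degree $2^{g-1}$. We also
bound the locus where log terminality fails, sharply on very general abelian
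varieties and in a weaker form on all simple ones.
\end{abstract}

\section{Introduction}

The aim of this paper is to extend Theorem 1.1 of \cite{CH}, on the
singularities of pluri-theta divisors, to polarizations whose degree is
exponential in the dimension. Throughout, $(A,L)$ is a complex polarized
abelian variety of dimension $g\geq 2$, of type $(d_{1},\ldots ,d_{g})$ with
$d_{1}\mid \cdots \mid d_{g}$, and of degree
\[
d=h^{0}(L)=d_{1}\cdots d_{g}.
\]
For an effective $\QQ$-divisor $\Delta $, we call $(A,\Delta )$ \emph{log
terminal} if every exceptional divisor over $A$ has positive log discrepancy,
and we write $\Sigma (\Delta )$ for the closed set where this fails. If
$\lfloor \Delta \rfloor =0$, this is Kawamata log terminality. If $\Delta $ is
a prime divisor, it says that $\Delta $ is normal with rational singularities.

Let $D\in |NL|$. For $d=1$, Koll\'{a}r (\cite{Ko}, Theorem 17.13) and Ein and
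Lazarsfeld \cite{EL} showed that $(A,\frac{1}{N}D)$ is log canonical. Building
on \cite{EL} and \cite{H}, Clemens and Hacon proved that it is log terminal if
$(A,L)$ is indecomposable, and that $mult_{p}D<Ng$ unless $(A,L)$ is a product
of elliptic curves. (For recent and finer results on the theta divisor itself
see \cite{KMPS}.) Debarre and Hacon \cite{DH} obtained log terminality for
simple $A$ with $(d+1)^{2}<4g$. Pareschi \cite{P} settled their conjecture by
reaching $d<g$ for simple $A$, and Jiang and Liu \cite{JL} extended his result
to general $(A,L)$. As far as we know, no range of degrees that is more than
linear in $g$ has been obtained.

Corollary \ref{c5.2} below gives the following explicit test. Put
\[
\sigma (2)=2,\qquad \sigma (c)=\prod_{p\leq (c+1)/2}p\quad (c\geq 3),\qquad
n(c)=\max (c+1,4),
\]
the product being over primes. Suppose that $g\geq 4$ and $d_{1}=1$, and that
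for some integer $0<\ell <g-1$ the number $\tau =1+\ell /(g-1)$ satisfies
\begin{equation}
\sigma (c)>\tau ^{c}\,d_{1}\cdots d_{n(c)}\qquad (2\leq c\leq g-1),
\label{test1}
\end{equation}
\begin{equation}
d<\frac{1}{(g-1)\,\tau ^{g}}\binom{g-1+\ell }{\ell }.  \label{test2}
\end{equation}
Then all the pairs $(A,\frac{1}{N}D)$ are log terminal when $(A,L)$ is
general. Here ``general'' refers to a dense Zariski open subset of the moduli
space which does not depend on $N$. For instance the test covers all $d\leq
2000$ when $g=41$ (take $\ell =7$) and all $d\leq 10^{10}$ when $g=101$ (take
$\ell =18$). From it we obtain:

\begin{theorem}
\label{t1}There is a number $g_{0}$ with the following property. Let $(A,L)$
be a general polarized abelian variety of dimension $g\geq g_{0}$ and of any
type with
\[
d\leq 1.39^{\,g}.
\]
Then for all $N\geq 1$ and all $D\in |NL|$:

i) The pair $(A,\frac{1}{N}D)$ is log terminal. In particular every member of
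$|L|$ is normal and has rational singularities.

ii) For every subvariety $Z$ of codimension $c\geq 2$ we have $mult_{Z}D<Nc$.
In particular $mult_{p}D<Ng$ for all $p\in A$.
\end{theorem}

\begin{proof}
i) Take $\ell =\lfloor 0.18(g-1)\rfloor $, so that $\tau \leq 1.18$. By
Stirling's formula the $g$-th root of the right side of (\ref{test2}) tends to
$(1.18/0.18)^{0.18}>1.40$. So (\ref{test2}) holds for large $g$.

Since $d<2^{g/2}$, we have $d_{n}=1$ for $n\leq g/2$. For $n(c)\leq g/2$,
condition (\ref{test1}) therefore follows from $\sigma (c)>1.18^{c}$. This
holds for $c\leq 4$ because $1.18^{4}<2$. It holds for $c\geq 5$ because $\log
1.18<1/6$ and Chebyshev's function satisfies $\vartheta (x)\geq x/3$ for
$x\geq 3$. For $n(c)>g/2$ we use
\[
d_{1}\cdots d_{n(c)}\leq d^{\,n(c)/g}\leq 1.39^{\,n(c)}
\]
and the prime number theorem, which gives $\sigma (c)=e^{c/2+o(c)}$. As
$1.18\cdot 1.39<\sqrt{e}$, condition (\ref{test1}) holds for these $c$ too
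once $g$ is large.

ii) Apply i) to the exceptional divisor obtained by blowing up the generic
point of $Z$.
\end{proof}

An exponential range is the most that can be true, since log terminality fails
on every $(A,L)$ of type $(1,2,\ldots ,2)$, where $d=2^{g-1}$ (Example
\ref{e1}). In \S 6 we drop all restrictions on the degree and find how large
$\Sigma $ can be.

\begin{theorem}
\label{t2}Suppose that every Hodge class on $A$ is a multiple of a power of
$L$, as is the case for very general $(A,L)$. Let $r$ be the number of indices
$i$ with $d_{i}>1$. Then for all $N\geq 1$ and $D\in |NL|$,
\[
\dim \Sigma (\tfrac{1}{N}D)\leq r-1,
\]
where $\dim \emptyset =-1$. In particular, if $d<2^{g-1}$, every member of
$|L|$ is normal. The bound $r-1$ is optimal for all $g$ and $r$, and so is the
bound $2^{g-1}$.
\end{theorem}

In \S 7 we return to Pareschi's hypothesis and obtain an exponential range in
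each fixed codimension.

\begin{theorem}
\label{t3}Let $A$ be simple and $D\in |NL|$. If $\Sigma (\frac{1}{N}D)$ is
non-empty of codimension $c$, then
\[
d\geq e^{-c}\,2^{g/c}.
\]
In particular, if $d<e^{-2}\,2^{g/2}$, every member of $|L|$ is normal.
\end{theorem}

The statement one would most like to have is log terminality for every simple
$A$ with $d<2^{g-1}$. We do not prove it. For general $A$ there remains the
gap between the bases $1.39$ and $2$, and for arbitrary simple $A$ we do not
control singular loci of large codimension.

The proof of Theorem \ref{t1} has three ingredients. In \S 2 we bound the
degree of $\Sigma (\Delta )$ from above. The recent theorems of Engel, de Gaay
Fortman and Schreieder \cite{EGFS}, \cite{ES} on the failure of the integral
Hodge conjecture bound this degree from below (\S 5). Together these force
$\Sigma (\Delta )$ to stay finite when $\Delta $ is enlarged by a fixed
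factor. In \S 3 and \S 4 we show that the enlarged divisor then imposes
exponentially many conditions at a single point.

Several ideas are borrowed. Proposition \ref{p2.1}i) is in the spirit of the
Esnault--Viehweg method of \S 9 of \cite{CH}. Counting jets at an isolated
singularity follows Musta\c{t}\u{a} and Popa \cite{MP}, and the passage to
monomial ideals follows \cite{dFEM}. The Jacobian ideal is used to detect
non-rational singularities in \cite{CKM}. Divisibility of cycle classes on
very general abelian varieties is used to control log canonical centers by
Jiang \cite{J}. The model for Proposition \ref{p7.1} is Ran's bound \cite{R}
for the degree of a nondegenerate subvariety.

\section{The degree of the non-log-terminal locus}

For a cycle $Z$ of codimension $c$ on $A$ put
\[
\lambda (Z)=\frac{c!\;Z\cdot L^{g-c}}{L^{g}},
\]
so that the class $L^{c}/c!$ has $\lambda =1$.

Call an effective $\QQ$-divisor $\Delta $ \emph{admissible} if either $\lfloor
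\Delta \rfloor =0$ or $\Delta $ is a prime divisor. Let $\II_{\Delta }$ be the
multiplier ideal of $\Delta $ in the first case and the adjoint ideal in the
second. Its cosupport is $\Sigma (\Delta )$, which has codimension at least
two.

We use standard facts about multiplier ideals and adjoint ideals of reduced
divisors (\cite{La}, \S \S 9.3--9.5). Both commute with \'{e}tale pull-back and
with restriction to a general very ample divisor. On a smooth projective
variety $S$ both satisfy
\begin{equation}
H^{1}(S,\omega _{S}\otimes M\otimes \II_{\Delta })=0\quad \text{if }M-\Delta
\text{ is ample.}  \label{nadel}
\end{equation}
For multiplier ideals this is Nadel vanishing. For adjoint ideals it follows
from Kawamata--Viehweg vanishing and the exact sequence
\begin{equation}
0\rightarrow \omega _{S}\rightarrow \omega _{S}(\Delta )\otimes \II_{\Delta
}\rightarrow \pi _{*}\omega _{\widetilde{\Delta }}\rightarrow 0,  \label{adj}
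\end{equation}
where $\pi :\widetilde{\Delta }\rightarrow \Delta $ is a resolution.

\begin{proposition}
\label{p2.1}Let $\Delta \equiv tL$ be admissible, and suppose that $\Sigma
(\Delta )$ is non-empty of codimension $c$. Let $Z$ be the cycle of
codimension $c$ of the scheme defined by $\II=\II_{\Delta }$.

i) We have $\lambda (Z)\leq t^{c}$.

ii) If $t=1$ and $H^{0}(\II\otimes L\otimes P)\neq 0$ for all $P\in
\mathrm{Pic}^{0}(A)$, then
\[
\lambda (Z)+d^{-c/g}\leq 1.
\]
\end{proposition}

\begin{proof}
i) Put $k=g-c$ and $H=3L$. Let $S$ be the intersection of $k$ very general
members of $|H|$, with $S=A$ if $k=0$. Let $\mu _{n}$ be multiplication by $n$
on $A$, and put $\II_{n}=\mu _{n}^{*}\II$. For every $n$, the ideal
$\II_{n}\OO_{S}$ is the multiplier or adjoint ideal of $\mu _{n}^{*}\Delta
|_{S}\equiv tn^{2}L|_{S}$, and its colength is
\[
\mu _{n}^{*}Z\cdot H^{k}=n^{2c}\,Z\cdot H^{k}.
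\]
Write
\[
\psi (j)=h^{0}(S,\II_{n}\OO_{S}(jH)),\qquad \beta =(H^{g}/c!)^{1/c},
\]
and let $m$ be the least integer greater than $k+tn^{2}/3$. Since $\omega
_{S}=\OO_{S}(kH)$, the vanishing (\ref{nadel}) gives, as $n\rightarrow \infty $,
\begin{equation}
\psi (m)=h^{0}(S,mH)-n^{2c}\,Z\cdot H^{k}=\beta ^{c}m^{c}\left( 1-t^{-c}\lambda
(Z)\right) +o(m^{c}).  \label{psi}
\end{equation}
The left side is non-negative, which proves i).

ii) Put $b=(1-\lambda (Z))^{1/c}$. We must show that $d\,b^{g}\geq 1$. The sheaf
$\mu _{n*}\OO_{A}$ is the sum of $n^{2g}$ elements of $\mathrm{Pic}^{0}(A)$, so
$h^{0}(\II_{n}\otimes \mu _{n}^{*}L)\geq n^{2g}$. As $mH-\mu _{n}^{*}L$ is ample,
and hence effective,
\[
h^{0}(A,\II_{n}(mH))\geq n^{2g}.
\]
If $k=0$, this and (\ref{psi}) finish the proof. If $k>0$, restricting to the
$k$ members of $|H|$ one after another gives
\begin{equation}
n^{2g}\leq \sum_{i=0}^{m}\binom{i+k-1}{k-1}\psi (m-i).  \label{sum}
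\end{equation}

Fix a flag on $S$ and let $\nu $ be the associated $\ZZ^{c}$-valued valuation.
The Okounkov body of $H|_{S}$ has volume $\beta ^{c}$ \cite{LM}. Given
$0<\epsilon <1$, choose a convex body $K$ in its interior of volume
$(1-\epsilon )^{c}\beta ^{c}$. By Theorem 1.6 of \cite{KK} there is an $i_{0}$,
independent of $n$, with the following property. For $i\geq i_{0}$, every
lattice point at sup-distance at most one from $iK$ is the value of $\nu $ on a
section of $iH|_{S}$.

Let $U_{j}$ be the union of the cubes $\nu (s)+[0,1)^{c}$, where $s$ runs over
the non-zero sections of $\II_{n}\OO_{S}(jH)$. Its volume is $\psi (j)$.
Multiplying sections shows that
\[
U_{m-i}+iK\subseteq U_{m}\qquad (i\geq i_{0}).
\]
So for $i\geq i_{0}$ with $\psi (m-i)\neq 0$, the Brunn--Minkowski inequality
gives
\[
\psi (m-i)^{1/c}\leq \psi (m)^{1/c}-(1-\epsilon )\beta i=\beta \left(
bm-(1-\epsilon )i\right) +o(m).
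\]
The terms of (\ref{sum}) with $i<i_{0}$ contribute $O(m^{c})$. Therefore, up to
$o(m^{g})$, the sum in (\ref{sum}) is at most
\[
\beta ^{c}m^{g}\int_{0}^{b/(1-\epsilon )}\frac{x^{k-1}}{(k-1)!}\left(
b-(1-\epsilon )x\right) ^{c}dx=\frac{H^{g}}{g!}\,\frac{m^{g}b^{g}}{(1-\epsilon
)^{k}}.
\]
Since $H^{g}m^{g}/g!\sim d\,n^{2g}$, we finish by letting $n\rightarrow \infty $
and then $\epsilon \rightarrow 0$.
\end{proof}

Generic vanishing supplies the hypothesis of ii) when $A$ is simple.

\begin{lemma}
\label{l2.2}If $A$ is simple and $\Delta \equiv L$ is admissible, then
$H^{0}(\II_{\Delta }\otimes L\otimes P)\neq 0$ for all $P\in
\mathrm{Pic}^{0}(A)$.
\end{lemma}

\begin{proof}
Put $\mathcal{F}=\II_{\Delta }\otimes L$ and $V^{i}=\{P:H^{i}(\mathcal{F}\otimes
P)\neq 0\}$. After twisting $L$ by an element of $\mathrm{Pic}^{0}(A)$ we may
assume that $N\Delta \in |NL|$ for some $N$, with $N=1$ if $\Delta $ is prime.

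If $\lfloor \Delta \rfloor =0$, the $V^{i}$ are the cohomological support loci
of $\omega _{X}\otimes \pi ^{*}L(-\lfloor \pi ^{*}\Delta \rfloor )$ on a log
resolution $\pi :X\rightarrow A$. If $\Delta $ is prime, then by (\ref{adj})
they agree away from the origin with those of $\omega _{\widetilde{\Delta }}$.
In both cases, away from the origin, they are finite unions of translates of
subtori and satisfy $V^{0}\supseteq V^{1}\supseteq \cdots $ (\cite{CH}, \S 8,
and \cite{EL}, \S 1).

Suppose $V^{0}\neq \mathrm{Pic}^{0}(A)$. As $A$ is simple, all the $V^{i}$ are
then finite. So the Fourier--Mukai transform of $\mathcal{F}$ has finite
support, and $\mathrm{ch}(\mathcal{F})$ is concentrated in degree zero
\cite{M}. This contradicts $c_{1}(\mathcal{F})=c_{1}(L)$.
\end{proof}

\section{A local estimate}

Let $E$ be a prime divisor on a smooth birational model $X$ of $A$, with center
a point $p\in A$, and put $v=\mathrm{ord}_{E}$. For a rational differential
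form $\omega $, let $v(\omega )$ be its order along $E$ as a section of $\Omega
_{X}^{\bullet }(\log E)$. Then
\[
v(dh)\geq v(h),\qquad v(\omega \wedge \omega ^{\prime })\geq v(\omega )+v(\omega
^{\prime }).
\]
If $x_{1},\ldots ,x_{g}$ is a regular system of parameters of $\OO_{A,p}$, then
\[
a(E)=v(dx_{1}\wedge \cdots \wedge dx_{g})
\]
is the log discrepancy of $E$ with respect to $A$. Fix $1\leq n\leq g$ and put
\[
B=v(dx_{1}\wedge \cdots \wedge dx_{n}).
\]
The inequalities above give $0<B\leq a(E)$.

\begin{lemma}
\label{l3.1}Let $\ell $ be a positive integer and $u=\ell /n$. The ideal
$\{h\in \OO_{A,p}:v(h)>uB\}$ has colength at least $\frac{1}{n}\binom{n+\ell
}{\ell }$.
\end{lemma}

\begin{proof}
It is enough to bound the colength of
\[
\mathfrak{c}=\{h\in \CC[x_{1},\ldots ,x_{n}]:v(h)>uB\},
\]
an ideal cosupported at the origin of $\CC^{n}$. Let $\gamma $ be its log
canonical threshold and $Y\rightarrow \CC^{n}$ a log resolution. The valuation
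$v$ has a center on $Y$. At a point of this center there are coordinates
$y_{i}$ in which $\mathfrak{c}$ is generated by $\prod y_{i}^{b_{i}}$ and
\[
dx_{1}\wedge \cdots \wedge dx_{n}=(\text{unit})\cdot \prod y_{i}^{a_{i}}\cdot
\frac{dy_{1}}{y_{1}}\wedge \cdots \wedge \frac{dy_{n}}{y_{n}},\qquad a_{i}\geq
\gamma b_{i}.
\]
Hence
\[
B\geq \sum a_{i}v(y_{i})\geq \gamma \,v(\mathfrak{c})>\gamma uB,
\]
so that $\gamma <1/u$.

Let $\mathfrak{c}_{0}$ be the initial ideal of $\mathfrak{c}$ for a monomial
order. It has the same colength, and by semicontinuity its log canonical
threshold is also less than $1/u$. By Howald's theorem \cite{Ho}, the point
$(u,\ldots ,u)$ lies outside the Newton polyhedron of $\mathfrak{c}_{0}$. So
there are $w_{i}\geq 0$ with $\sum w_{i}=1$ such that $\sum w_{i}e_{i}>u$
whenever $x^{e}\in \mathfrak{c}_{0}$.

If $|e|\leq \ell $, the average of $\sum w_{i}e_{i}$ over the cyclic
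permutations of $e$ is $|e|/n\leq u$. Thus each orbit of the cyclic group of
order $n$ on the $\binom{n+\ell }{\ell }$ monomials of degree at most $\ell $
contains a monomial outside $\mathfrak{c}_{0}$.
\end{proof}

\section{A criterion for log terminality}

\begin{theorem}
\label{t4.1}Let $0<\ell <g-1$ be an integer and $\tau =1+\ell /(g-1)$. Suppose
that (\ref{test2}) holds and that:

a) every prime divisor $Y\not\equiv L$ on $A$ has $\lambda (Y)\geq 2$;

b) every subvariety $Z$ of codimension $c$, with $2\leq c\leq g-1$, has $\lambda
(Z)>\tau ^{c}$.

\noindent Then $(A,\Delta )$ is log terminal for every effective $\QQ$-divisor
$\Delta \equiv L$.
\end{theorem}

\begin{proof}
We can write $\Delta $ as a convex combination of prime divisors numerically
equivalent to $L$ and of an effective $\QQ$-divisor $\Delta ^{\prime }\equiv L$
having no such component. By a), the coefficients of $\Delta ^{\prime }$ are at
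most $1/2$. Log discrepancies are affine functions of the boundary. So we may
assume either that $\Delta $ is prime or that its coefficients are at most
$1/2$.

Suppose that some exceptional divisor $E$ has $v(\Delta )\geq a(E)$, where
$v=\mathrm{ord}_{E}$. By b) and Proposition \ref{p2.1}i), $\Sigma (\Delta )$ is
finite, so the center of $E$ is a point $p$. We use the notation of \S 3 with
$n=g-1$, so that $u=\tau -1$.

We claim that, for a suitable ordering of the $x_{i}$, there are effective
$\QQ$-divisors $\Gamma \equiv tL$, with $t$ arbitrarily close to $\tau $, such
that
\begin{equation}
\lfloor \Gamma \rfloor =0,\qquad v(\Gamma )\geq a(E)+uB.  \label{gamma}
\end{equation}

Case 1: the coefficients of $\Delta $ are at most $1/2$.

Since $\tau <2$ and $B\leq a(E)$, we may take $\Gamma =\tau \Delta $.

Case 2: $\Delta $ is prime.

Let $f$ be a local equation of $\Delta $ at $p$ and put $f_{i}=\partial
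f/\partial x_{i}$. Order the coordinates so that $v(f_{g})$ is least among the
$v(f_{i})$. From
\[
dx_{1}\wedge \cdots \wedge dx_{g-1}\wedge df=f_{g}\,dx_{1}\wedge \cdots \wedge
dx_{g}
\]
we get $B+v(f)\leq v(f_{g})+a(E)$. As $v(f)\geq a(E)\geq B$, the Jacobian ideal
$\mathfrak{j}=(f,f_{1},\ldots ,f_{g})$ of $\Delta $ satisfies
$v(\mathfrak{j})\geq B$.

The bundle of first-order differential operators on $\OO_{A}(\Delta )$ is an
extension of $T_{A}$ by $\OO_{A}$, so it is nef. Applying the operators to the
section defining $\Delta $ maps this bundle onto $\mathfrak{j}\otimes
\OO_{A}(\Delta )$. Let $\pi :X\rightarrow A$ be a log resolution with
$\mathfrak{j}\OO_{X}=\OO_{X}(-F)$. Then $\pi ^{*}\Delta -F$ is nef, and $F$ is
exceptional.

For rational $\epsilon >0$, the divisor $(1+\epsilon )\pi ^{*}\Delta -F$ is nef
and big. It is therefore $\QQ$-linearly equivalent to an effective divisor
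$G_{X}$ with arbitrarily small coefficients. Put $G=\pi _{*}G_{X}$. Then $\pi
^{*}G=G_{X}+F$, so $G\equiv (1+\epsilon )L$ and $v(G)\geq B$. Now
\[
\Gamma =(1-\epsilon )\Delta +\left( u+\frac{\epsilon \,a(E)}{B}\right) G
\]
satisfies (\ref{gamma}) if the coefficients of $G$ are small enough. Its class
tends to $\tau L$ as $\epsilon \rightarrow 0$. This proves the claim.

The values of $\lambda $ on cycles form a discrete set, so b) remains true with
$t$ in place of $\tau $ when $t$ is close to $\tau $. By Proposition
\ref{p2.1}i), the cosupport of $\II_{\Gamma }$ is finite. The same proposition
with $c=g$ then shows that $\II_{\Gamma }$ has colength at most $t^{g}d$.

On the other hand, each $h\in \II_{\Gamma ,p}$ satisfies $v(h)>v(\Gamma
)-a(E)\geq uB$. So Lemma \ref{l3.1} gives
\[
\frac{1}{g-1}\binom{g-1+\ell }{\ell }\leq t^{g}d.
\]
Letting $t\rightarrow \tau $ contradicts (\ref{test2}).
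\end{proof}

\section{General abelian varieties}

Let $(X,\Theta )$ be a very general principally polarized abelian variety of
dimension $n$. Suppose that $m\,\Theta ^{c}/c!$ is the class of an algebraic
cycle with integer coefficients, where $2\leq c<n$. By Theorem 1.1 of
\cite{ES}, every prime $p\leq (c+1)/2$ divides $m$. By Theorem 1.1 of
\cite{EGFS}, $m$ is even if $n\geq 4$. Thus
\begin{equation}
\sigma (c)\mid m\qquad \text{if }n\geq n(c).  \label{ES}
\end{equation}

Fix a type, and let $T$ be a connected fine moduli space of polarized abelian
varieties of this type with level structure. The components of the relative
Chow variety of the universal family are proper over $T$. They are countable in
number, and only finitely many parametrize cycles of any given degree.

\begin{lemma}
\label{l5.1}Let $g\geq 4$ and let $(A,L)$ be very general. Every subvariety
$Z\subset A$ of codimension $c$, with $2\leq c\leq g-1$, satisfies
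\[
\lambda (Z)\geq \frac{\sigma (c)}{d_{1}\cdots d_{n(c)}}.
\]
\end{lemma}

\begin{proof}
Write $\lambda =\lambda (Z)$ and $n=n(c)$. The Hodge classes on $A$ are the
multiples of powers of $L$ (\cite{BL}, \S 17.4), so $[Z]=\lambda L^{c}/c!$.
Since $A$ is very general, $Z$ lies in a component of the relative Chow variety
which maps onto $T$. Hence $\lambda L^{c}/c!$ is the class of a cycle on
\emph{every} polarized abelian variety of the given type.

Let $(X,\Theta )$ be a very general principally polarized abelian variety of
dimension $n$. Choose an isogeny $f:X^{\prime }\rightarrow X$ such that
$f^{*}\Theta $ has type $(d_{1},\ldots ,d_{n})$. Its degree is $d_{1}\cdots
d_{n}$. Take the product of $X^{\prime }$ with an abelian variety of type
$(d_{n+1},\ldots ,d_{g})$. Restrict the cycle on this product to $X^{\prime }$,
and push it forward by $f$. The result is a cycle on $X$ of class
\[
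d_{1}\cdots d_{n}\,\lambda \,\Theta ^{c}/c!,
\]
and (\ref{ES}) applies.
\end{proof}

\begin{corollary}
\label{c5.2}Suppose that $g\geq 4$ and $d_{1}=1$, and that (\ref{test1}) and
(\ref{test2}) hold for some integer $0<\ell <g-1$. Then there is a dense Zariski
open subset of $T$ over which $(A,\Delta )$ is log terminal for every effective
$\QQ$-divisor $\Delta \equiv L$.
\end{corollary}

\begin{proof}
Consider the effective divisors with $\lambda <2$ whose class is not that of
$L$, together with the non-zero effective cycles of codimension $2\leq c\leq
g-1$ with $\lambda \leq \tau ^{c}$. These fill out finitely many components of
the relative Chow variety. Their image in $T$ is closed.

A very general $(A,L)$ carries none of these cycles, by Lemma \ref{l5.1},
condition (\ref{test1}), and the fact that $L$ generates its N\'{e}ron--Severi
group. So the complement of the image is dense. Over it, Theorem \ref{t4.1}
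applies.
\end{proof}

\section{Polarizations of arbitrary degree}

\begin{proof}[Proof of Theorem \ref{t2}]
The bound is trivial if $r=g$, so assume $d_{1}=1$. Then $L$ generates the
N\'{e}ron--Severi group. Hence $A$ is simple and $\Delta =\frac{1}{N}D$ is
admissible.

Suppose that $\Sigma (\Delta )$ is non-empty of codimension $c\leq g-r$. Since
$d_{1}=\cdots =d_{c}=1$, the class $L^{c}/c!$ is integral and primitive. So the
cycle $Z$ of Proposition \ref{p2.1} has $\lambda (Z)\geq 1$. But Lemma
\ref{l2.2} and Proposition \ref{p2.1}ii) give $\lambda (Z)<1$. This proves that
$\dim \Sigma (\Delta )\leq r-1$.

If $d<2^{g-1}$, then $r\leq g-2$. Every member of $|L|$ is then normal in
codimension one, and hence normal. Optimality is shown by the two examples
below.
\end{proof}

\begin{example}
\label{e1}Let $(A,L)$ have type $(1,2,\ldots ,2)$. There is an isogeny
$f:X\rightarrow A$ of degree two with $f^{*}L\equiv 2\Theta $, where $\Theta $
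is a theta divisor of a principal polarization. The divisor $D=f_{*}\Theta $
pulls back to the sum of $\Theta $ and a translate of $\Theta $. So $D\equiv L$,
and $D$ is singular in codimension one. A translate of $D$ is thus a non-normal
member of $|L|$.
\end{example}

\begin{example}
Let $(A,L)$ have type $(1,\ldots ,1,n,\ldots ,n)$, with $r$ entries equal to
$n>1$. If $r=g$, then $|L|$ contains $n$ times a divisor, so that $\dim \Sigma
=g-1$.

If $1\leq r<g$, take an isogeny $f:X\rightarrow A$ with $f^{*}L\equiv n\Theta $
and $\Theta $ principal. Let $Y\subset X$ be a smooth complete intersection of
members of $|3\Theta |$ of dimension $r-1$. Vanishing to order $g$ along $Y$
imposes at most $Cn^{r-1}$ conditions on sections of $f^{*}L$, where $C$ depends
only on $g$. Since $h^{0}(L)=n^{r}$, for $n>C$ some $D\in |L|$ has multiplicity
at least $g$ along $f(Y)$. Then $\dim \Sigma (D)\geq r-1$.
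\end{example}

\section{Simple abelian varieties}

On a simple abelian variety the class of a subvariety need not be proportional
to a power of $L$. The next result replaces the divisibility arguments of \S 5
and \S 6.

\begin{proposition}
\label{p7.1}If $A$ is simple and $Z\subset A$ is a subvariety of codimension
$c\geq 2$, then
\[
\lambda (Z)\geq d^{-c/g}-\frac{c^{2}}{g}.
\]
\end{proposition}

\begin{proof}
We may assume $c^{2}<g$, so that $k=g-c\geq c$. Let $Z^{\circ }$ be the smooth
locus of $Z$, and let $R$ be the rank of the restriction map $H^{0}(\Omega
_{A}^{k})\rightarrow H^{0}(\Omega _{Z^{\circ }}^{k})$.

Step 1: $R\geq \binom{k}{c}$.

Let $\Lambda $ be the set of pairs $(z,w)$ with $z\in Z^{\circ }$, $0\neq w\in
H^{0}(\Omega _{A}^{1})$ and $w|_{T_{z}Z}=0$. It is smooth of dimension $g$. The
projection $\gamma :\Lambda \rightarrow H^{0}(\Omega _{A}^{1})$ has finite
fibers, because a curve on which $w$ vanishes generates a proper abelian
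subvariety.

Regard $w$ locally as the differential of a linear function. The kernel of
$d\gamma $ at $(z,w)$ is the kernel of the Hessian at $z$ of this function on
$Z$. Let $\Lambda _{e}$ be the locus where this kernel has dimension $e\geq 1$.
The restriction of $\gamma $ to each component of $\Lambda _{e}$ is generically
an immersion, so $\dim \Lambda _{e}\leq g-e$. Hence the fiber of $\Lambda _{e}$
over a general $z$ has dimension at most $c-e$.

Near such a point choose linear coordinates $x_{1},\ldots ,x_{k},y_{1},\ldots
,y_{c}$ in which $Z$ is given by
\[
y_{j}=q_{j}(x)+O(|x|^{3}),
\]
with $q_{j}$ quadratic forms. The $c\times k$ matrix of linear forms $(\partial
q_{j}/\partial x_{i})$ drops rank exactly on the union of the kernels of the
forms $\sum w_{j}q_{j}$ with $w\neq 0$. Apart from the origin, this union has
dimension at most
\[
\max_{e}\left( (c-e-1)+e\right) =c-1.
\]
So the ideal of maximal minors has the generic codimension $k-c+1$. The
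Eagon--Northcott complex is then its minimal resolution (\cite{E}, Theorem
A2.10). In particular the $\binom{k}{c}$ maximal minors are linearly
independent.

Let $\eta \neq 0$ be a constant $(k-c)$-form in the $dx_{i}$. The restriction of
$dy_{1}\wedge \cdots \wedge dy_{c}\wedge \eta $ to $Z$ has leading term
$dq_{1}\wedge \cdots \wedge dq_{c}\wedge \eta $. This is a non-trivial
combination of the minors, so it is not zero. Step 1 follows.

Step 2: an integrality statement.

Cup product with $[Z]$ and with $L^{c}/c!$ gives two maps $H^{0}(\Omega
_{A}^{k})\rightarrow H^{c}(\Omega _{A}^{g})$, the second an isomorphism. Let
$\Phi $ be the first followed by the inverse of the second. Up to a common
constant, the two maps correspond to the hermitian forms
\[
\int_{Z}\eta \wedge \overline{\eta },\qquad \int_{A}\frac{L^{c}}{c!}\wedge \eta
\wedge \overline{\eta }.
\]
So $\Phi $ has $R$ positive eigenvalues, and its other eigenvalues are zero.
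Computing in a basis orthonormal for $L$ gives
\[
\mathrm{tr}\,\Phi =\frac{Z\cdot L^{k}}{k!\,d}=\binom{g}{c}\lambda (Z).
\]
Let $\Pi $ be the product of the positive eigenvalues, and put
$M=\binom{g-1}{c-1}$. We claim that $d^{M}\Pi $ is an algebraic integer.

It suffices to show that $d^{M}\Pi $ lies in every valuation ring $O$ of $\CC$.
Put $W=H^{1}(A,\ZZ)\otimes O$ and $F=W\cap H^{1,0}$. The module $W/F$ is finitely
generated and torsion free, hence free. So $F$ is a free direct summand of $W$
of rank $g$. An integral class of type $(j,j)$ therefore defines an element of
$\bigwedge^{j}F\otimes \bigwedge^{j}(W/F)$.

In this way $L$ gives a $g\times g$ matrix $Q$ over $O$. Its determinant is $d$
times a unit, because $L^{g}/g!=d$. The class $L^{c}/c!$ gives the matrix $\pm
\bigwedge^{c}Q$, and $[Z]$ gives a matrix $Q_{Z}$ over $O$. For a suitable sign,
\[
(\det Q)^{M}\det (s+\Phi )=\det \left( s\,{\textstyle\bigwedge^{c}}Q\pm
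Q_{Z}\right) \in O[s].
\]
The lowest non-zero coefficient is $d^{M}\Pi $ up to a unit, which proves the
claim.

Step 3: conclusion.

Some conjugate of $d^{M}\Pi $ has absolute value at least one. The operator $\Phi
$ is defined by algebraic cycle classes in $H^{c}(A,\Omega _{A}^{c})$. So
conjugating $(A,L,Z)$ by an automorphism of $\CC$ conjugates $\Pi $, and it
leaves $d$, $R$ and $\lambda (Z)$ unchanged. We may therefore assume $\Pi \geq
d^{-M}$.

Put $y=d^{-c/g}$ and $\phi =R/\binom{g}{c}$. By Step 1,
\[
1\geq \phi \geq \binom{g-c}{c}\Big/\binom{g}{c}\geq 1-\frac{c^{2}}{g}.
\]
The inequality of arithmetic and geometric means, followed by Bernoulli's
inequality, now gives
\[
\lambda (Z)\geq \phi \,d^{-M/R}=\phi \,y^{1/\phi }\geq \phi +y-1\geq
y-\frac{c^{2}}{g}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Suppose first that $\Delta =\frac{1}{N}D$ is not admissible. Then $\Delta -Y$ is
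effective and non-zero for some prime divisor $Y$. As $A$ is simple, the integral
classes $Y$ and $L-Y$ are both ample. So
\[
(L^{g})^{1/g}\geq (Y^{g})^{1/g}+((L-Y)^{g})^{1/g}\geq 2\,(g!)^{1/g},
\]
that is, $d\geq 2^{g}$.

If $\Delta $ is admissible, then $c\geq 2$. Lemma \ref{l2.2} and Propositions
\ref{p2.1}ii) and \ref{p7.1} give
\[
2\,d^{-c/g}\leq 1+\frac{c^{2}}{g}\leq e^{c^{2}/g},
\]
which is the stated bound.

Finally, a member $D$ of $|L|$ which is not normal is singular in codimension
one. Then $\Sigma (D)$ has codimension at most two, so $d\geq e^{-2}\,2^{g/2}$.
\end{proof}

\end{document}
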